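\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\ld}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\dl}{\delta}
\newcommand{\ta}{\theta}
\newcommand{\ka}{\kappa}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\ind}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cS}{\mathcal S}

\begin{document}

\title[The quintic NLS on the circle at the critical regularity]
{On the quintic nonlinear Schr\"odinger equation on the circle at the critical regularity}
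\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The quintic nonlinear Schr\"odinger equation on the circle is well-posed above its scaling critical space $L^2$ and exhibits norm inflation below it. We prove that in $L^2$ itself mass cannot escape to infinite frequency in a short time. As a consequence, every $L^2$ initial datum has a mass-conserving solution in $C_tL^2_x$ which is a strong limit of smooth solutions, and which is global when the mass is small. The solution map extends continuously to a dense $G_\dl$ set of $L^2$ data. Uniqueness for every datum is left open.
\end{abstract}

\maketitle

\section{Introduction}

We study the quintic nonlinear Schr\"odinger equation (NLS) on $\T=\R/2\pi\Z$:
\begin{equation}\label{NLS}
\begin{cases}
i\partial_tu+\partial_x^2u=\pm|u|^4u,\\
u|_{t=0}=u_0,
\end{cases}
\qquad (x,t)\in\T\times\R .
\end{equation}
Smooth solutions conserve the mass $\int|u|^2$ and the energy $\int\frac12|\partial_xu|^2\pm\frac16|u|^6$.

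\subsection{The scaling critical regularity}

For the nonlinearity $|u|^{2\sigma}u$, $\sigma\in\mathbb N$, the critical Sobolev exponent in one dimension is $s_{\rm crit}=\frac12-\frac1\sigma$. When $\sigma=1$, Oh--Wang \cite{OW}, building on Christ--Colliander--Tao \cite{CCT}, proved norm inflation in $H^{s_{\rm crit}}(\T)$. It is caused by a fast transfer of energy from high to low frequencies. When $\sigma\ge3$, the equation is locally well-posed in $H^{s_{\rm crit}}(\T)$; see Wang \cite{W}, following Herr--Tataru--Tzvetkov \cite{HTT}. This leaves \eqref{NLS}, for which $s_{\rm crit}=0$.

Bourgain \cite{Bo} proved local well-posedness of \eqref{NLS} in $H^s(\T)$ for $s>0$, and norm inflation holds for $s<0$ \cite{K2}. On the line the equation is locally well-posed in $L^2$ \cite{CW}. On the circle, however, the $L^6$ Strichartz estimate loses a logarithm \cite{Bo}, and Kishimoto \cite{K1} showed that Picard iteration fails in $L^2(\T)$ even for small data. Recent work includes the small-mass global theory of Skouloudis--Yu \cite{SY} in positive Sobolev spaces and the sharp Strichartz estimates of Deng--Fan--Guo--Guo--Luo \cite{DFGGL}. The latter authors point out that the logarithmic loss keeps $L^2$ data out of reach. To our knowledge, even the existence of solutions for general $L^2(\T)$ data has been open since \cite{Bo}.

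\subsection{Main results}

As noted in \cite{OW}, conservation of mass excludes norm inflation at $s=0$. The question behind norm inflation still makes sense there: can a definite amount of mass travel between bounded and arbitrarily high frequencies in an arbitrarily short time? Our main theorem shows that it cannot, for data in a compact subset of $L^2$.

\begin{theorem}\label{THM:1}
There is $\eps_0>0$ with the following property. Let $\phi\in L^2(\T)$ and let $B$ be the open ball of radius $\eps_0$ about $\phi$ in $L^2(\T)$. Then there is $T>0$, which may be taken arbitrarily large if $\phi=0$, such that for every $p<6$:
\begin{itemize}
\item[(i)] The solutions to \eqref{NLS} with smooth data in $B$ exist on $[0,T]$ and form a bounded subset of $L^p(\T\times[0,T])$.
\item[(ii)] If the smooth data range over a subset of $B$ which is precompact in $L^2$, then the solutions form a precompact subset of $C([0,T];L^2)\cap L^p(\T\times[0,T])$.
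\end{itemize}
In particular, every $u_0\in L^2(\T)$ has a local distributional solution in $C_tL^2_x\cap\bigcap_{p<6}L^p_{x,t}$ which conserves mass. If $\|u_0\|_{L^2}<\eps_0$, there is a global such solution.
\end{theorem}

We call any limit of smooth solutions in $C([0,T];L^2)$ a \emph{limit solution}. For generic data the limit solution is unique and depends continuously on the data.

\begin{theorem}\label{THM:2}
Let $B$ and $T$ be as in Theorem \ref{THM:1}. There is a dense $G_\dl$ subset $\mathcal G$ of $B$, containing $B\cap C^\infty$, with the following property. Each $u_0\in\mathcal G$ has exactly one limit solution $u$ on $[0,T]$. If $u_m$ are any limit solutions with $u_m(0)\to u_0$ in $L^2$, then $u_m\to u$ in $C([0,T];L^2)$.
\end{theorem}

At frequency $N$ the nonlinearity acts on the time scale $1/\log N$, which tends to zero. This time scale was used by Herr--Kwak \cite{HK} for the cubic NLS in $H^s(\T^2)$, $s>0$. Our main new point is that the logarithm is produced only by interactions among comparable frequencies. More precisely, two linear waves with widely separated frequencies are rarely large at the same place (Proposition \ref{PROP:sep}). Mass therefore needs time about $1/\log N$ to cross one dyadic block, and these times have a divergent sum.

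A second difficulty is that an $L^2$ solution involves infinitely many of these time scales at once. We sort its Fourier coefficients by size and show that the resulting pieces are close to martingale differences in $x$. This allows us to sum them without loss.

The starting point is a weak-type $L^6$ estimate (Proposition \ref{PROP:weak}). In view of \cite{DFGGL}, we claim no priority for its scalar form on the full time circle. We need a localized, vector-valued form, and we prove it from scratch. The proof combines a stopping time with the high-low method of Guth--Maldague--Wang \cite{GMW} and the broad-narrow dichotomy of Bourgain--Guth \cite{BG}. The asymmetric mean value in Lemma \ref{LEM:cell} is familiar from efficient congruencing; see \cite{Li}. Lemma \ref{LEM:count} is in the spirit of the additive energy bounds in \cite{DZ,KaT}. The use of $V^2$ norms on short intervals to obtain a priori bounds follows Koch--Tataru \cite{KT}.

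\begin{remark}
Our results fall short of full well-posedness in $L^2(\T)$. We do not prove uniqueness of limit solutions for data outside $\mathcal G$, nor uniqueness among distributional solutions.
\end{remark}

The sign in \eqref{NLS} is irrelevant below, and negative times follow by time reversal. The letters $c$ and $C$ denote small and large positive constants which may change from line to line.

\section{Function spaces on logarithmic time scales}\label{SEC:2}

Measures are normalized so that $|\T|=1$, and we identify the time interval $[0,2\pi)$ with $\T$. For $S\subset\Z$, $P_S$ is the Fourier projection in $x$. The projections $P_{\le N}$, $P_{>N}$ and $P_N=P_{\le N}-P_{\le N/2}$ are sharp. With $\mathbf u(t)=e^{-it\partial_x^2}u(t)$, set
\[
\|u\|_{V^p(I)}=\sup_{t\in I}\|u(t)\|_{L^2}+\sup_{t_0<t_1<\cdots\ \text{in } I}\Big(\sum_j\|\mathbf u(t_{j+1})-\mathbf u(t_j)\|_{L^2}^p\Big)^{1/p}.
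\]
Stopping each time $\mathbf u$ has moved by $2^{-i}$ gives the following standard decomposition \cite{HHK}. If $u\in C(I;L^2)$ and $\|u\|_{V^p(I)}\le1$, then
\begin{equation}\label{atoms}
u=\sum_{i\ge0}u^{(i)},
\end{equation}
where $I$ splits into $O(2^{pi})$ intervals, on each of which $u^{(i)}$ is a linear solution of norm $O(2^{-i})$. No new spatial frequencies appear. Applying this with $p=2$ gives
\begin{equation}\label{l3}
\sum_N\|P_Nu\|_{V^3(I)}^3\les\|u\|_{V^2(I)}^3 .
\end{equation}

For $T\le2\pi$ and $u\in C([0,T];L^2)$, define
\[
\|u\|_X=\sup\big\{\|P_Su\|_{V^2(I)}:\ n\in\mathbb N,\ \#S\le2^n,\ I\subset[0,T],\ |I|\le1/n\big\}.
\]
This norm dominates the $L^\infty_tL^2_x$ norm. It does not increase under Fourier projections, or when $u$ is continued to $[0,2\pi]$ by the linear flow. For smooth $u$ it is continuous in $T$. Throughout the paper,
\[
b=b(R)=\exp\big((\log R)^{1/3}\big).
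\]
The next three propositions are proved in Sections \ref{SEC:weak}--\ref{SEC:est}.

\begin{proposition}\label{PROP:near}
Let $|I|\le1/n$, and let $u_1,u_2\in C(I;L^2)$ each have at most $2^n$ spatial frequencies. Then
\begin{equation}\label{L6}
\|u_1\|_{L^6(\T\times I)}\les\|u_1\|_{V^3(I)} .
\end{equation}
If $8\le R\le n^{1/100}$, $u_1=P_{\le N/R}u_1$ and $u_2=P_Nu_2$, then
\begin{equation}\label{bil}
\|u_1u_2\|_{L^3(\T\times I)}\les b^{-c}\|u_1\|_{V^3(I)}\|u_2\|_{V^3(I)} .
\end{equation}
\end{proposition}

\begin{proposition}\label{PROP:X}
If $\|u\|_X\le1$, $\ld>0$ and $|I|\le1/n$, then
\[
|\{|u|>\ld\}|\les\ld^{-6}\log(2+\ld),\qquad \int_{\T\times I}\min(|u|,2^n)^6\les1 .
\]
In particular, $\|u\|_{L^p(\T\times[0,T])}\les_p\|u\|_X$ for $p<6$.
\end{proposition}

\begin{proposition}\label{PROP:far}
Let $N$ be large and $L\ge(\log\log N)^5$. If $u_1=P_{\le N}u_1$ and $u_2=P_{>2^LN}u_2$, then
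\[
\int_{\T\times[0,T]}|u_1u_2\cdots u_6|\les\prod_{i=1}^6\|u_i\|_X .
\]
\end{proposition}

\section{Proof of Theorem \ref{THM:1}}

We first prove the theorems, assuming the propositions of Section \ref{SEC:2}.

\subsection{A priori bound}

\begin{lemma}\label{LEM:duh}
Let $z$ be a smooth solution to $(i\partial_t+\partial_x^2)z=Pf$, where $P$ is a Fourier projection and $|f|\les|g|+|u_1\cdots u_5|$. Then
\[
\|z\|_X\les\|z\|_{L^\infty_tL^2_x}+\|g\|_{L^{6/5}_{x,t}}+\prod_{i=1}^5\|u_i\|_X .
\]
The same holds with a sum of boundedly many quintic products.
\end{lemma}

\begin{proof}
Let $\#S\le2^n$ and $|I|\le1/n$. By duality, the $2$-variation of $P_S\mathbf z$ on $I$ is at most $\sup_\varphi\int_{\T\times I}|f\varphi|$. Here $\varphi$ is piecewise a linear solution with frequencies in $S$, and the masses of its pieces sum to at most $1$. Thus $|\varphi|\le2^{n/2}$, and $\|\varphi\|_{L^6}\les1$ by \eqref{L6}. This handles $g$. If $\|u\|_X\le1$, Proposition \ref{PROP:X} gives
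\[
\int_{\T\times I}|u|^5|\varphi|\les\|\varphi\|_{L^6}^6+\int_{\T\times I}\min(|u|,2^n)^6+2^{n/2}\int_{|u|>2^n}|u|^5\les1 .
\]
Now normalize the $u_i$ and use $|u_1\cdots u_5|\le\sum|u_i|^5$.
\end{proof}

Choose $N_0$ with $\|P_{>N_0}\phi\|_{L^2}\le\eps_0$. For a smooth solution with data in $B$, put $u_\flat=P_{\le N_0}u$ and $u_\sharp=u-u_\flat$. Then $|u_\flat|\le C_\phi$. If $\phi=0$, we instead put $u_\flat=0$ and $T=1$, and all terms containing $C_\phi$ are absent. We claim that, for small $T=T(\phi)$,
\begin{equation}\label{apriori}
\|u_\sharp\|_X\les\eps_0 .
\end{equation}
As long as $\|u_\sharp\|_X\le1$, Proposition \ref{PROP:X} and H\"older's inequality give $\|u\|_{L^5_{x,t}}\les_\phi T^c$. Hence the mass of $u_\flat$ changes by at most $C_\phi T^c\le\eps_0^2$, and conservation of mass gives $\|u_\sharp(t)\|_{L^2}\le3\eps_0$. By Lemma \ref{LEM:duh},
\[
\|u_\sharp\|_X\les\eps_0+C_\phi T^{5/6}+\|u_\sharp\|_X^5 .
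\]
A continuity argument proves \eqref{apriori} on the part of $[0,T]$ where $u$ exists. There, the Gagliardo--Nirenberg inequality gives $\|u\|_{L^6_x}^6\les C_\phi+\eps_0^4\|u\|_{H^1}^2$. The energy therefore controls the $H^1$ norm for either sign, and $u$ exists on all of $[0,T]$. This proves (i) for this $T$.

\subsection{Transfer of mass}

Set $y(n)=\|P_{>2^n}u\|_X$.

\begin{proposition}\label{PROP:tail}
For every smooth solution with data in $B$ and every $n\ge n(\phi)$,
\begin{equation}\label{tail}
y(3n)\le C\|P_{>2^n}u(0)\|_{L^2}+\tfrac1{10}\,y(n/2).
\end{equation}
\end{proposition}

\begin{proof}
Let $N\in[2^n,2^{2n}]$ be dyadic and $L=\lceil(\log2n)^5\rceil$. We have
\[
\frac d{dt}\|P_{>N}u\|_{L^2}^2=\pm2\operatorname{Im}\int_\T|u|^4u\,\overline{P_{>N}u}\,dx .
\]
Split $u$ into $u_\flat$ and the four parts of $u_\sharp$ cut out by the frequencies $2^{-L}N$, $N$ and $2^LN$, and expand. The terms with all six factors above $N$ add up to a real number and drop out. Each remaining nonzero term has a factor below $N$ and a factor above $N$. It also has at least two factors above $2^{-L}N\ge2^{n/2}$. We estimate the integrals over $\T\times[0,T]$ of the absolute values of these terms.

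\smallskip\noindent
$\bullet$ \textbf{Case 1:} one factor is $u_\flat$. We put this factor in $L^\infty$ and the others in $L^5$. This gives $C_\phi T^cy(n/2)^2\le\eps_0^4\,y(n/2)^2$ for small $T$.

\smallskip\noindent
$\bullet$ \textbf{Case 2:} no factor is $u_\flat$, and one lies below $2^{-L}N$ or above $2^LN$. Proposition \ref{PROP:far} applies to this factor and one on the other side of $N$. By \eqref{apriori}, the contribution is $O(\eps_0^4\,y(n/2)^2)$.

\smallskip\noindent
$\bullet$ \textbf{Case 3:} all factors lie between $2^{-L}N$ and $2^LN$. Decompose them into dyadic blocks $N_1,\dots,N_6\in[2^{n/2},2^{3n}]$, and let $d=\log_2(\max N_i/\min N_i)$, so that $1\le d\le2L$. Cut $[0,T]$ into $O(n)$ intervals $I$ of length at most $1/(4n)$. Proposition \ref{PROP:near} with $R=\min(2^d,n^{1/100})$ gives
\[
\int_{\T\times I}\prod_i|P_{N_i}u|\les d^{-10}\prod_i\|P_{N_i}u\|_{V^3(I)} .
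\]
A given sextuple of blocks occurs for at most $d$ values of $N$. By \eqref{l3}, the sum of the Case 3 contributions over all $N$ is therefore
\[
\les\sum_I\sum_{2^{n/2}<N'\le2^{3n}}\|P_{N'}u\|_{V^3(I)}^6\les n\,y(n/2)^6 .
\]
There are $n+1$ values of $N$. For one of them the contribution is $O(\eps_0^4\,y(n/2)^2)$.

\smallskip
Using this value of $N$, we obtain
\[
\|P_{>2^{2n}}u\|_{L^\infty_tL^2_x}\le\|P_{>2^n}u(0)\|_{L^2}+C\eps_0^2\,y(n/2).
\]
Finally, let $u'=P_{>2^{2n}}u$. The nonlinearity of $u-u'$ has no frequencies above $2^{3n}$. Hence $P_{>2^{3n}}(|u|^4u)=P_{>2^{3n}}f$ with $|f|\les|u'|(|u_\flat|^4+|u_\sharp|^4+|u'|^4)$. For small $T$, Lemma \ref{LEM:duh} gives $y(3n)\les\|u'\|_{L^\infty_tL^2_x}+\eps_0^4\,y(2n)$. This proves \eqref{tail} when $\eps_0$ is small.
\end{proof}

Let the data range over a precompact set, and let $y_\infty=\lim_n\sup_uy(n)$. This is finite by \eqref{apriori}, and \eqref{tail} gives $y_\infty\le y_\infty/10$. Thus the high frequencies are uniformly small in $L^\infty_tL^2_x$. Each Fourier coefficient is equicontinuous in time, by (i) with $p>5$. The Arzel\`a--Ascoli theorem gives precompactness in $C([0,T];L^2)$, and interpolation with (i) gives it in $L^p_{x,t}$.

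Convergence in $L^5_{x,t}$ allows us to pass to the limit in \eqref{NLS}, and convergence in $C_tL^2_x$ preserves the mass. If $\phi=0$, the ball $B$ is invariant, so we may repeat the argument on successive unit time intervals. This proves Theorem \ref{THM:1}.

\section{On the continuity of the solution map}

\begin{proof}[Proof of Theorem \ref{THM:2}]
Let $U$ and $U+z$ be smooth solutions on $[0,T]$, and fix $q>6$. Consider a time interval of length at most $1$, starting at $t_0$, on which $\|U\|_{L^q_{x,t}}\le\dl\le1$. Since $|z|^6$ is real, Proposition \ref{PROP:X} gives
\[
\|z\|_{L^\infty_tL^2_x}^2-\|z(t_0)\|_{L^2}^2\les\int\big(|U|^4|z|^2+|U||z|^5\big)\les\dl^4\|z\|_X^2+\|z\|_X^5 .
\]
Lemma \ref{LEM:duh} with $g=|U|^4z$ then yields
\[
\|z\|_X\les\|z(t_0)\|_{L^2}+\dl^2\|z\|_X+\|z\|_X^{5/2}+\|z\|_X^5 .
\]
Fix a small $\dl$, use a continuity argument, and iterate over finitely many intervals. We find that $\|z\|_{C([0,T];L^2)}\le C\|z(0)\|_{L^2}$ whenever $\|z(0)\|_{L^2}\le1/C$, where $C$ depends only on $q$, $T$ and $\|U\|_{L^q}$.

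For $u_0\in B$, let $o(u_0)$ be the limit as $r\to0$ of the diameter in $C([0,T];L^2)$ of the set of smooth solutions with data within $r$ of $u_0$. The function $o$ is upper semicontinuous, and we have just shown that it vanishes at smooth data. Hence $\mathcal G=\{o=0\}$ is a dense $G_\dl$ set. The remaining assertions follow from the definition of a limit solution.
\end{proof}

\section{Large values of free waves: Part 1}\label{SEC:weak}

A \emph{free wave} is a finite sum $F=\sum a_ke_k$, where $e_k=e^{i(kx-k^2t)}$, regarded as a function on $\T^2$. We write
\[
m_k=|a_k|^2,\qquad m(F)=\sum m_k,\qquad \al=\max|a_k|,\qquad F_\ta=P_\ta F,\qquad m_\ta=m(F_\ta).
\]
For a pair of waves, $\al$ is the larger of the two maxima. The length of an interval of integers is its cardinality. By Galilean invariance we may translate all frequencies by an integer.

For an arc $I$ of times, put $|E|_I=|E\cap(\T\times I)|$ and $\rho_I(t)=(1+\operatorname{dist}(t,I)/|I|)^{-10}$. Fix a trigonometric polynomial $\chi_I(t)$ of degree $O(1/|I|)$ with $\ind_I\le\chi_I\les\rho_I$, and take $\chi_\T=1$. Finally, let
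\[
\psi_p(s)=\min(|s|^8,|s|^p),\qquad w(\ld)=|I|+\min(1,\ld\al).
\]

\begin{proposition}\label{PROP:weak}
Let $m(F)\le1$. Then for $\ld>0$,
\begin{equation}\label{weak}
|\{|F|>\ld\}|_I\les\ld^{-6}w(\ld).
\end{equation}
If the $\ta$ are disjoint intervals with $m_\ta\le\eta\le1$ and $G=\sum|F_\ta|^2$, then for $\ld\ge2$,
\begin{equation}\label{square}
|\{G>\ld^2\}|_I\les\eta\log^C(2/\eta)\,\ld^{-6}w(\ld\eta^{-1/2}).
\end{equation}
\end{proposition}

We will use three immediate consequences of these bounds and of the inequality $w(A\ld)\le Aw(\ld)$, $A\ge1$. First, by homogeneity,
\begin{equation}\label{weakm}
|\{|F|>\ld\}|_I\les m(F)^3\ld^{-6}w(\ld/m(F))\le m(F)^2\ld^{-6}w(\ld).
\end{equation}
Second, summing over translates of $I$ gives the same bounds on all of $\T^2$ for $\chi_I^{1/2}F$ and, when $\ld\ge C$, for $\chi_IG$. Third, summing over dyadic heights gives $\int\psi_4(\chi_IF/\ld)\les\ld^{-6}w(\ld)$.

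For any set $\mathcal P$ of pairs $k\ne l$, we have
\begin{equation}\label{var}
\int\chi_I\Big|\sum_{\mathcal P}a_k\overline{a_l}\,e_k\overline{e_l}\Big|^2\les\sum_{\mathcal P}\Big(|I|+\frac1{|k-l|}\Big)m_km_l .
\end{equation}
Indeed, different values of $k-l$ are orthogonal in $x$. For fixed $k-l=d$, the terms are orthogonal on every time interval of length $\pi/|d|$.

\subsection{Transversal waves}

\begin{lemma}\label{LEM:broad}
Let $F_1,F_2$ have mass at most $1$ and frequencies in two intervals at distance $D\ge1$, each of length $O(D)$. Then $|\{|F_1|,|F_2|>\ld\}|_I\les\ld^{-6}w(\ld)$.
\end{lemma}

\begin{proof}
Let $A$ be a large constant. We may assume that $\ld\ge A$ and that all frequencies are $O(D)$. If the set is nonempty then $\ld\les D\al$, so we may enlarge $I$ to have $|I|\ge1/D$.

The modes with $|a_k|>4/\ld$ contribute at most $\ld/4$, and we discard them. Partition the remaining frequencies of each wave into $O(\ld^2/A^2)$ intervals $\tau$ of mass at most $\eta=A^2\ld^{-2}$. Put $f_\tau=\chi_IF_\tau$ and $g=\sum|f_\tau|^2$, summing over both waves. By Cauchy--Schwarz, $\sum_{l\in\tau\setminus\{k\}}m_l/|k-l|\les\min(\eta,\al\eta^{1/2})$. Thus, by \eqref{var}, $g$ is the sum of a bounded function and a function whose squared $L^2$ norm is $O(\eta\,w(\ld))$.

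Lift to $\R^2$ with the coordinates $(x,Dt)$, and let $\mathcal M$ be the Hardy--Littlewood maximal operator. For a large $C_0$ independent of $A$, the periodic set $\Omega=\{\mathcal Mg>C_0\}$ has density $O(\eta\,w(\ld))$. Outside $\Omega$ we have $\sum|f_\tau|\les\ld/A$, so the set in the lemma lies in $\Omega$.

Decompose $\Omega$ into Whitney squares, subdivided to have side at most $1$. Let $Q$ be one of them, with side $r$. The averages of $g$ over all enlargements of $Q$ are $O(1)$. This follows from the Whitney property or, at scales at least $1$, from the bound on the mass.

The function $f_\tau$ has spectrum in a ball of radius $O(|\tau|)$. Hence $\sum_{|\tau|\le1/r}|f_\tau|^2\les1$ on $Q$, and these intervals contribute $O(\ld/A)$ there. Let $h_i$ be the sum of the other $f_\tau$ belonging to $F_i$, multiplied by a Schwartz function adapted to $Q$ which is at least $1$ on $Q$ and has spectrum in the ball of radius $1/r$. The summands have boundedly overlapping spectra, so $\|h_i\|_{L^2(\R^2)}^2\les r^2$.

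The spectra of $h_1$ and $h_2$ lie in $O(1/r)$-neighborhoods of two transversal arcs. Any translate of the first meets the reflection of the second in measure $O(r^{-2})$. By Cauchy--Schwarz on the Fourier side,
\[
\|h_1h_2\|_{L^2}^2\les r^{-2}\|h_1\|_{L^2}^2\|h_2\|_{L^2}^2\les|Q| .
\]
So the set occupies a fraction $O(\ld^{-4})$ of each $Q$. Summing over $Q$ proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{PROP:weak}}

Fix a bound on the number of nonzero coefficients, and let $\mathbf D\in[1,\infty)$ be the best constant in \eqref{weak} for such waves.

\begin{lemma}\label{LEM:sq}
The bound \eqref{square} holds with constant $O(\mathbf D)$.
\end{lemma}

\begin{proof}
Let $\Psi$ be an even convex function comparable to $\min(s^4,s^2)$. It suffices to bound $\int_{\T\times I}\Psi\big(\ld^{-2}\sum(|F_\ta|^2-m_\ta)\big)$. Merge consecutive intervals into $O(1/\eta)$ groups of mass at most $\eta$. For each group, $\sum|F_\ta|^2$ is the average of $|\sum\pm F_\ta|^2$ over the signs. By convexity we may therefore assume that there are $O(1/\eta)$ intervals. We may also assume that $I=\T$ or $|I|\ge\ld\eta^{-1/2}\al$.

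Let $H_\ta=\chi_I(|F_\ta|^2-m_\ta)$, let $M$ be the degree of $\chi_I$, and write $(\xi,\omega)$ for space-time frequencies. By \eqref{var}, the part of $\sum H_\ta$ with $|\xi|\le2M$ has squared $L^2$ norm $\les M\al^2\les\eta\ld^{-2}|I|$. The rest of $H_\ta$ is $\Pi_\ta H_\ta$, where $\Pi_\ta$ projects onto
\[
\big\{|\xi|>2M,\quad 2\min\ta-\tfrac12\le-\omega/\xi\le2\max\ta+\tfrac12\big\}.
\]
These regions are disjoint. Each is the union of two intersections of three half-planes, so $\Pi_\ta$ has norm $O(q^3)$ on $L^q$, $q\ge2$, by the M.~Riesz theorem. The map $(h_\ta)\mapsto\sum\Pi_\ta h_\ta$ thus has norm at most $1$ from $\ell^2L^2$ to $L^2$, and $O(q^3/\eta)$ from $\ell^qL^q$ to $L^q$. Taking $q=6+\log(1/\eta)$ and interpolating, it has norm $O(q^3\eta^{-1/2})$ from $\ell^4L^4$ to $L^4$.

Write $H_\ta=H'_\ta+H''_\ta$, where $H'_\ta$ is the part with $|H_\ta|>\eta\ld^2$. By \eqref{weak} for $\eta^{-1/2}F_\ta$,
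\[
\|H'_\ta\|_{L^2}^2\les\mathbf D\eta^2\ld^{-2}|I|,\qquad\|H''_\ta\|_{L^4}^4\les\mathbf D\eta^4\ld^2|I| .
\]
Hence $\ld^{-4}\|\sum\Pi_\ta H'_\ta\|_{L^2}^2+\ld^{-8}\|\sum\Pi_\ta H''_\ta\|_{L^4}^4\les\mathbf Dq^{12}\eta\ld^{-6}|I|$, as required.
\end{proof}

\begin{lemma}\label{LEM:whitney}
Let $m(F)\le1$, let $\ka$ be large, and let $\ld\ge\ka^5$. There are at most $\ka^{30}$ disjoint intervals $\ta$ with $m_\ta\le1/\ka$ such that
\[
\Big|\Big\{\big|F-\sum F_\ta\big|>\ld/2\Big\}\Big|_I\les\mathbf D\ka^{-1}\ld^{-6}w(\ld).
\]
Any two of them are either adjacent and of comparable length, or at distance $\ges$ the larger length.
\end{lemma}

\begin{proof}
The modes with $m_k>1/\ka$ contribute at most $\ka^{1/2}$. Cover the others by $O(\ka)$ disjoint intervals of mass at most $1/\ka$. Give each a Whitney decomposition, with lengths growing geometrically from a singleton at either end. Keep the Whitney intervals of mass greater than $\ka^{-30}$.

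Let $F'$ be the sum of the remaining Whitney pieces, and let $G'$ be the sum of their squared moduli. By Littlewood--Paley theory in $x$, the map $(h_\ta)\mapsto\sum P_\ta h_\ta$ has norm $O(\ka)$ from $L^p(\ell^2)$ to $L^p$ for $p=4,8$. Split according to whether $G'>\ld^2$, and use Lemma \ref{LEM:sq} with $\eta=\ka^{-30}$. This gives
\[
\int_{\T\times I}\psi_4(F'/\ld)\les\ka^8\int_{\T\times I}\psi_4(\sqrt{G'}/\ld)\les\ka^8\big(\ld^{-8}|I|+\mathbf D\ka^{-10}\ld^{-6}w(\ld)\big).\qedhere
\]
\end{proof}

Call one of these intervals \emph{active} at a point if $|F_\ta|>\ld\ka^{-31}$ there. Where $|\sum F_\ta|>\ld/2$, either two non-adjacent intervals are active or some $|F_\ta|$ exceeds $\ld/8$. Lemma \ref{LEM:broad} handles the first event. By \eqref{weakm}, the second has measure $\les\mathbf D\sum m_\ta^2\,\ld^{-6}w(\ld)$. The case $\ld<\ka^5$ is trivial. Therefore $\mathbf D\le C_\ka+C\mathbf D/\ka$, and a large $\ka$ gives $\mathbf D\les1$. This proves Proposition \ref{PROP:weak}.

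\section{Large values of free waves: Part 2}

\subsection{Widely separated waves}

We now improve Lemma \ref{LEM:broad} when one of the intervals is short compared with the distance.

\begin{proposition}\label{PROP:sep}
Let $\ld\ge R\ge2$. Let $F_1,F_2$ have mass at most $1$ and frequencies in intervals $J_1,J_2$ at distance $D$, with $|J_1|\les D/R$ and $|J_2|\les D$. If $I=\T$ or $|I|\ge R\ld\al$, then
\[
|\{|F_1|,|F_2|>\ld\}|_I\les b^{-c}\ld^{-6}|I| .
\]
\end{proposition}

We may assume that $R$ is a large power of $16$. After splitting the waves into $O(1)$ pieces and changing $D$ by a constant factor, $J_1$ and $J_2$ are real intervals of lengths $D/R$ and $D/100$, at a distance between $D$ and $CD$. Fix an integer power $K$ of $b$ with $R^{1/2000}\le K\le R^{1/1000}$.

We say that a subset of $\R$ is \emph{sparse above} $\ell$ if, for every $s\ge\ell$, each of its $s$-separated subsets has at most $b^4$ points in any interval of length $R^{1/4}s$. The following lemma is proved in Appendix \ref{SEC:APP}.

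\begin{lemma}\label{LEM:count}
Let $A\subset\R$ be a $1$-separated set of at most $n\le K^2$ points, and let $\cA\subset A^3$. Suppose that the difference $(\Delta_1,\Delta_2,\Delta_3)$ of any two elements of $\cA$ satisfies
\begin{equation}\label{mono}
|\beta_1\Delta_1+\beta_2\Delta_2-\beta_3\Delta_3|\le\tfrac14\quad\text{for some }\beta_i\in[\tfrac12,2].
\end{equation}
Then, for $f\ge0$,
\[
\sum_{\cA}f(x_1)f(x_2)f(x_3)\les n^{1/2-\gamma}\|f\|_{\ell^2}^3
\]
with $\gamma=0$. If $A$ is sparse above $1$, we may take $\gamma=c/\log b$.
\end{lemma}

\begin{lemma}\label{LEM:cell}
Let $F,F'$ be Fourier projections of $F_1,F_2$, in either order, and let $J\in\{J_1,J_2\}$ be the interval belonging to $F$. Suppose that the frequencies of $F$ lie in at most $n\le K^2$ dyadic intervals of length $\ell$. Suppose also that $F'$ has mass at most $\eta\in[K^{-2},1]$ in each dyadic interval of length at most $\ell|J|/D$. Then, for $\ld/K\le\mu\le\ld$,
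\[
|\{|F|,|F'|>\mu\}|_I\les(\log R)^C\,n^{1/3-\gamma}\eta^{1/3}\,\mu^{-6}|I|
\]
with $\gamma=0$. If the frequencies of $F$ are sparse above $\ell$, we may take $\gamma=c/\log b$.
\end{lemma}

\begin{proof}
We may assume $\ell\le|J|$, since otherwise we can take $\ell\sim|J|$ and $n=O(1)$. Sort the intervals $\ta$ of length $\ell$ by mass and position into $O(\log R)$ classes. At the cost of a power of $\log R$, and after decreasing $n$, we may assume that $m_\ta\le2/n$ and that the $\ta$ are $C_1\ell$-separated, with $C_1$ a large constant. If the set is nonempty, then $\mu\le n\max(\ell,1)\al$, which forces $\ell\ge1/|I|$.

Translate so that $0\in J$, and choose a frequency $c_\ta$ of each $F_\ta$. The spectrum of $\chi_IF_\ta$ lies in a box of size $O(\ell)\times O(\ell|J|)$ about $(c_\ta,-c_\ta^2)$. Let $Q_\ta$ be a smooth multiplier adapted to this box and equal to $1$ on it. We choose the kernels of the $Q_\ta$ to be modulations of a single $\varphi$ with $\|\varphi\|_{L^1}\les1$. Let $\sigma$ run over the dyadic intervals of the largest length $\ell'\le\ell|J|/D$, and put
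\[
G=\chi_I^2\sum|F_\ta|^2,\qquad G'=\chi_I^2\sum|F'_\sigma|^2 .
\]

\emph{Step 1: truncation.} Let $Y=\{R^{-1/10}\le G/\mu^2\le R^{1/10}\}$, and set
\[
h_\ta=Q_\ta(\ind_Y\chi_IF_\ta),\qquad h=\sum h_\ta,\qquad g=\sum|h_\ta|^2\les|\varphi|*(\ind_YG).
\]
In $\chi_IF-h$, the part coming from smaller values of $G$ is $O(n^{1/2}R^{-1/20}\mu)$. By \eqref{square}, the part coming from larger values has squared $L^2$ norm $O(nR^{-3/20}\mu^{-4}|I|)$. Both are negligible. It therefore suffices to prove
\begin{equation}\label{goal}
\int|h|^4\chi_I^2|F'|^2\les(\log R)^Cn^{1/3-\gamma}\eta^{1/3}|I| .
\end{equation}

\emph{Step 2: counting.} The integral of $h_{\ta_1}h_{\ta_2}\overline{h_{\ta_3}h_{\ta_4}}\,\chi_I^2F'_\sigma\overline{F'_{\sigma'}}$ vanishes unless there are frequencies $k\in\sigma$ and $k'\in\sigma'$ of $F'$ such that, with $c_i=c_{\ta_i}$,
\begin{align*}
c_1+c_2-c_3-c_4&=k'-k+O(\ell),\\
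c_1^2+c_2^2-c_3^2-c_4^2&=k'^2-k^2+O(\ell|J|).
\end{align*}
Subtract these relations for two such sextuples with the same $\ta_4$ and $\sigma$. We obtain
\begin{align*}
\Delta c_1+\Delta c_2-\Delta c_3&=\Delta k'+O(\ell),\\
s_1\Delta c_1+s_2\Delta c_2-s_3\Delta c_3&=s'\Delta k'+O(\ell|J|),
\end{align*}
where $|s_i|\le2|J|\le D/50$ and $|s'|\ge2D$. The second relation shows that $\sigma$ and the four $\ta_i$ leave $O(1)$ choices of $\sigma'$. Eliminating $\Delta k'$ gives \eqref{mono} for the points $c_\ta/(C_1\ell)$, with $\beta_i=1-s_i/s'$.

We now use $|F'_\sigma F'_{\sigma'}|\le|F'_\sigma|^2+|F'_{\sigma'}|^2$, the symmetry between $\sigma$ and $\sigma'$, Lemma \ref{LEM:count}, and $\sum|h_{\ta_4}|\le(ng)^{1/2}$. The result is
\[
\int|h|^4\chi_I^2|F'|^2\les n^{1-\gamma}\int g^2G' .
\]

\emph{Step 3: integration.} By \eqref{square} and the hypothesis on $I$,
\[
\|g\|_{L^3}^3\les(\log R)^Cn^{-1}|I|,\qquad\|g\|_{L^2}^2\les R^{1/10}\mu^{-2}|I|,\qquad\|g\|_{L^\infty}\les R^{1/10}\mu^2 .
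\]
The regions $G'<R^{-1/2}\mu^2$ and $G'>R^{1/2}\mu^2$ contribute $O(R^{-2/5}|I|)$ to $\int g^2G'$, by the last two bounds and \eqref{square}. On the remaining region, $\int G'^3\les(\log R)^C\eta|I|$. H\"older's inequality gives \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PROP:sep}]
The modes with $m_k\ge K^{-2}$ contribute at most $K$, and we remove them from both waves. We may assume that $J_1\subset[0,\infty)$ and, by \eqref{weakm}, that $m(F_1)\ge1/K$. For a frequency $k$ of $F_i$, let $\ell^i_\eta(k)$ be the least length of a dyadic interval which contains $k$ and carries $F_i$-mass at least $\eta$. It is $\infty$ if there is no such interval.

Call a frequency $k$ of $F_1$ \emph{fast at level} $\eta\in\{1,b^{-1},\dots,K^{-1}\}$ if
\[
\ell^1_\eta(k)\le R^{1/2}\ell^1_{\eta/b^2}(k)<\infty .
\]
Call $k$ \emph{slow} if it is fast at no level. This splits $F_1$ into $O(\log R)$ classes. Powers of $\log R$ are harmless, so we may treat one class at a time.

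We claim that the slow frequencies with $\ell^1_{1/K}(k)\le\ell$ are sparse above $\ell$. Let $s\ge\ell/2$ be dyadic, and consider the dyadic interval of length $R^{1/2}s$ containing such a $k$. Its mass lies in $[\eta,b\eta)$ for some level $\eta$. Since $k$ is slow, the dyadic interval of length $s$ containing $k$ has mass at least $\eta/b^2$. So at most $b^3$ of the subintervals of length $s$ contain such frequencies, and the claim follows.

For the class that is fast at level $\eta$, put $\eta'=\eta/b$. For the slow class, put $\eta=1/K$ and $\eta'=b\eta$. Assign the \emph{scale} $\ell^1_\eta(k)$ to each frequency of the class, and the scale $R\ell^2_{\eta'}(k)$ to each frequency of $F_2$. Let $\ell$ be dyadic, and consider a piece of the class and a piece of $F_2$. Lemma \ref{LEM:cell} gains a factor $(\log R)^Cb^{-1/3}$ in each of the following cases.

\smallskip\noindent
$\bullet$ \textbf{Case (a):} the first piece has scales $\le\ell$ and the second has scales $>\ell$. The first lies in at most $1/\eta$ intervals of length $\ell$. The second has mass at most $\eta'$ in intervals of length $\ell/R$. The gain is $b^{-1/3}$ for a fast class, and $b^{1/3}K^{-c/\log b}\le b^{-1/3}$ for the slow class.

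\smallskip\noindent
$\bullet$ \textbf{Case (b):} the first piece has scales $\ge\ell$ and the second has scales $\le\ell$. The second lies in at most $1/\eta'$ intervals of length $\ell/R$. For either type of class, the first has mass at most $\eta'/b$ in intervals of that length. We apply the lemma in the opposite order.

\smallskip
Let $\ka=b^{1/30}$. Partition the scales into $O(\ka)$ consecutive blocks, each of which is a single scale or carries mass at most $1/\ka$, with $\infty$ in a block of its own. Split both waves accordingly. Every pair of pieces falls under (a) or (b), unless both come from the same block and this block has mass at most $1/\ka$.

Outside a set of measure $\les\ka^8(\log R)^Cb^{-1/3}\ld^{-6}|I|$, no pair of type (a) or (b) has both pieces larger than $c\ld/\ka$. If both waves exceed $\ld$ at a point outside this set, then only one block has pieces larger than $c\ld/\ka$. That block has mass at most $1/\ka$, and its pieces exceed $\ld/2$. By \eqref{weakm}, such points have total measure $\les\ka^{-1}\ld^{-6}|I|$. This proves the proposition.
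\end{proof}

\subsection{A version with only one free wave}

For nonlinear solutions we need a form of Proposition \ref{PROP:sep} which asks very little of the high-frequency function.

\begin{proposition}\label{PROP:soft}
Let $R$ be large and $\ld\ge R^2$. Let $F$ have mass at most $1$ and frequencies in $[-N,N]$, and let $I=\T$ or $|I|\ge R\ld\al$. Suppose that $v\in L^2(\T^2)$ and that the Fourier coefficients of $|v|^2$ vanish on
\begin{equation}\label{cone}
\{|\xi|\ge\ld^2R^{-4},\ |\omega|\le R^4N|\xi|\}.
\end{equation}
Then the set $E=\{|F|>\ld,\ |v|>1\}\cap(\T\times I)$ satisfies
\[
\int_E|F/\ld|^2\les b^{-c}\Big(\ld^{-6}|I|+\int\rho_I\psi_2(v)\Big).
\]
\end{proposition}

\begin{proof}
Since $\int_E|F/\ld|^4\les\ld^{-6}|I|$, it suffices by Cauchy--Schwarz to bound $|E|$.

\emph{Step 1: reduction to a few clusters.} Apply Lemma \ref{LEM:whitney} with $\ka$ a sufficiently small power of $b$. If $\operatorname{diam}(\ta\cup\ta')\ge R\min(|\ta|,|\ta'|)$, then Proposition \ref{PROP:sep} applies to $F_\ta$ and $F_{\ta'}$. After removing a set of measure $O(\ka^{-1}\ld^{-6}|I|)$ from $E$, we may assume that $|\sum F_\ta|>\ld/2$ and that no such pair is active.

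A \emph{cluster} $\cC$ is specified by an integer $i\ge0$ and an interval of length $\ell=R^{i+3}$ with endpoints in $\frac\ell2\Z$. It consists of all $\ta$ in that interval with $|\ta|\ge R^i$. Each $\ta$ belongs to $O(1)$ clusters. At each remaining point of $E$ the active intervals lie in a single cluster, and then $F_\cC=\sum_{\ta\in\cC}F_\ta$ satisfies $|F_\cC|>\ld/4$.

Let $\eps=\ka^{-1/100}$. By \eqref{weakm}, the clusters of mass at most $\eps$ account for measure $O(\eps\ld^{-6}|I|)$. There are $O(1/\eps)$ other clusters. Fix one of them. We may assume that $|F_\cC|>\ld/4$ somewhere, so that $\ell\ges\ld^2$ and $\ell\ges1/|I|$.

\emph{Step 2: one cluster.} Let $f=\chi_IF_\cC$, $G=\sum|F_\ta|^2$ and $Y=\{\mathcal M_x(\chi_IG)\le\eps^8\ld^2\}$, where $\mathcal M_x$ is the maximal operator in $x$. By \eqref{square}, $|Y^c|\les\ka^{-1/2}\eps^{-24}\ld^{-6}|I|$. Splitting at $|f|=\ld/\eps$, we get
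\begin{equation}\label{Yc}
\int_{Y^c}|f|^2\les\eps^3\ld^{-4}|I| .
\end{equation}
Let $h=f\ind_Y\ind_{|f|>c\ld}$, so that $\|h\|_{L^2}^2\les\ld^{-4}|I|$. The intervals of $\cC$ have length at least $R^i$. By local orthogonality, the average of $|F_\cC|^2$ over an $x$-interval of length $R^{-i}$ is $O(\mathcal M_xG)$ at every point of that interval. Hence every such average of $|h|^2$ is $O(\eps^8\ld^2\chi_I)$.

The spectrum of $f$ lies in a box of size $O(\ell)\times O(\ell N)$. Let $Q$ be a smooth multiplier adapted to this box, with $Qf=f$. If $c$ is small, \eqref{Yc} shows that $|f|>\ld/4$ implies $|Qh|>\ld/8$, outside a set of measure $O(\eps^3\ld^{-6}|I|)$.

Let $W$ be obtained from $|Qh|^2/\ld^2$ by a smooth multiplier in $\xi$ which equals $1$ for $|\xi|\le R^i$ and vanishes for $|\xi|\ge2R^i$. The spectrum of $|Qh|^2/\ld^2-W$ lies in \eqref{cone}. Moreover, $|W|\les\eps^8\rho_I$ and $\|W\|_{L^1}\les\ld^{-6}|I|$. Splitting at $|v|=\eps$ gives
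\[
\ld^{-2}\int|Qh|^2|v|^2=\int W|v|^2\les\eps^2\ld^{-6}|I|+\eps^2\int\rho_I\psi_2(v).
\]
This bounds the measure of $\{|Qh|>\ld/8,\ |v|>1\}$. Summing over the $O(1/\eps)$ clusters completes the proof.
\end{proof}

\section{Proof of the space-time estimates}\label{SEC:est}

\subsection{Proof of Proposition \ref{PROP:near}}

It suffices to treat free waves of mass $1$, with $|I|=1/n$. Indeed, by \eqref{atoms} with $p=3$, the estimates for free waves give
\[
\|u_1^{(i)}\|_{L^6}\les2^{-i/2},\qquad\|u_1^{(i)}u_2^{(j)}\|_{L^3}\les\min\big(2^{-(i+j)/2},\,8^{i+j}b^{-c}\big),
\]
and these sum to the desired bounds.

Let $\ld$ and $\mu$ be dyadic, with $1\le\ld\le2^n$. Let $F^\mu$ be the part of $F$ with $\frac12<\mu|a_k|\le1$, and let $\nu_\mu$ be its mass. Write $F=F^{\rm I}+F^{\rm II}+F^{\rm III}+F^{\rm IV}$ according to the ranges
\[
\mu<\ld/8,\qquad\ld/8\le\mu\le R\ld,\qquad R\ld<\mu\le nR\ld,\qquad\mu>nR\ld .
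\]
Then $|F^{\rm I}|\le\ld/4$. For $\mu\ge\ld/8$, \eqref{weakm} gives
\begin{equation}\label{band}
\ld^6\big|\{|F^\mu|>c\ld(\ld/\mu)^{1/12}\}\big|_I\les\nu_\mu^2\Big(\frac\mu\ld\Big)^{1/2}\Big(\frac1n+\frac\ld\mu\Big).
\end{equation}
For \eqref{L6}, take $R=1$. The sum of \eqref{band} over $\ld$ and $\ld/8\le\mu\le n\ld$ is $O(1)$. Also $\ld^6|\{|F^{\rm IV}|>\ld/4\}|_I\les1/n$ for each of the $O(n)$ values of $\ld$. This proves \eqref{L6}.

For \eqref{bil}, we may assume that the frequencies of $F_2$ have one sign. In view of \eqref{L6}, it suffices to prove
\[
\sum_\ld\ld^6|\{|F_1|,|F_2|>\ld\}|_I\les b^{-c}.
\]
The heights $\ld\le R^2$ contribute $O(R^{12}/n)$. By \eqref{band}, the sets where some $|F_i^{\rm III}|>\ld/4$ contribute $O(R^{-1/2}+(R/n)^{1/2})$. By Proposition \ref{PROP:sep}, the pair $F_1^{\rm IV},F_2^{\rm IV}$ contributes $O(b^{-c}/n)$ for each $\ld$. Every other pair contains some $F_i^{\rm II}$. By Proposition \ref{PROP:sep} and \eqref{weakm} with $I=\T$, it contributes
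\[
\les\min\big(b^{-c},m(F_i^{\rm II})^2\big)\le b^{-c/2}m(F_i^{\rm II}).
\]
Since $\sum_\ld m(F_i^{\rm II})\les\log R$, this proves \eqref{bil}.

\subsection{Proof of Proposition \ref{PROP:X}}

Let $\|u\|_X\le1$, and continue $u$ to $[0,2\pi]$ by the linear flow. For $|I|\le1/n$, the set
\[
S(I,n)=\Big\{k:\sup_{t\in I}|\widehat u(k,t)|>2^{-n}\Big\}
\]
has $O(16^n)$ elements. To see this for large $n$, let $S$ be any subset with $\#S\le32^n$. Then $\|P_Su\|_{V^2(I)}\les1$, so $P_S\mathbf u$ stays within $2^{-n-1}$ of a family of $O(4^n)$ vectors in the unit ball. Each of these has $O(4^n)$ coefficients larger than $2^{-n-1}$. Hence $\#S\les16^n$.

Let $n_0$ be a large power of $2$, and set $n_{j+1}=2^{n_j/128}$ and $\eps_j=1/n_j$ for $j\ge1$ (with $n_1=2^{n_0/128}$). Let $\cI_j$ be the partition of $[0,2\pi)$ into $n_j$ equal intervals, and let $I_j(t)\in\cI_j$ contain $t$. Put
\[
S_j(t)=\bigcup_{i\le j}S(I_i(t),n_i),\qquad u^j=P_{S_j(t)\setminus S_{j-1}(t)}u,\qquad S_{-1}=\emptyset .
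\]
Then $u=\sum_{j\ge0}u^j$ is an orthogonal sum at each time, and $\|u^j\|_{V^2}\les1$ on each interval of $\cI_j$.

For $j\ge1$ we approximate $u^j$ by free waves. Cut time into intervals $I$ of length $\eps_j^{10}$, and let $I^*$ be the concentric interval of length $\eps_j^9$. Call $I$ good if $I^*$ lies in one interval of $\cI_j$ and $e^{-it\partial_x^2}u^j$ oscillates by at most $\eps_j$ on $I^*$. By the $V^2$ bound, the other intervals have total length $O(\eps_j^6)$. On a good $I$, let $F_j$ be the free wave which agrees with $u^j$ at the midpoint. Elsewhere let $F_j=0$. Put $\pi_j=m(F_j)+\eps_j$, which is constant on each $I$. Then
\begin{gather}
\Big\|u-u^0-\sum_{j\ge1}F_j\Big\|_{L^2(\T^2)}\les\eps_1,\qquad\|\widehat{F_j}(t)\|_{\ell^\infty}\le\eps_j^{128},\qquad\|\widehat{F_j}(t)\|_{\ell^1}\les4^{n_j},\label{levels}\\
\sum_{j\ge1}\sum_I\pi_j(I)\rho_I(t)\les\sum_{j\ge1}\big(\|u^j(t)\|_{L^2}^2+\eps_j\big)\les1 .\label{weights}
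\end{gather}
For \eqref{weights}, treat the cases $t\in I^*$ and $t\notin I^*$ separately.

Let $\cS=(\sum_{j\ge1}|F_j|^2)^{1/2}$ and $I_0\in\cI_0$. For the wave $\pi_j^{-1/2}F_j$ on $I$, we have $w\les|I|$ at all heights up to $\eps_j^{-100}$. The function $\psi_2(\sqrt s)$ is comparable to a convex function of $s$. Thus Jensen's inequality and \eqref{weak} give, for $0<\ld\le1/\eps_1$,
\begin{equation}\label{S}
\int_{\T\times I_0}\psi_2(\cS/\ld)\les\sum_j\int_{\T\times I_0}\pi_j\,\psi_2\big(\pi_j^{-1/2}F_j/\ld\big)\les\ld^{-6}|I_0| .
\end{equation}

\begin{lemma}\label{LEM:mart}
If $\ld\le\eps_1^{-1/20}$ and $1/\ld\le\dl\le c$, then
\[
|\{|u-u^0|>\ld,\ \cS\le\dl\ld\}|_{I_0}\les\dl^2\ld^{-6}|I_0| .
\]
\end{lemma}

\begin{proof}
By \eqref{levels}, we may replace $u-u^0$ by $\sum F_j$. Fix $t$. There are $O(1/\dl)$ indices with $\pi_j>\dl$, and they contribute $O(\dl^{1/2}\ld)$ where $\cS\le\dl\ld$. Split the other indices into residue classes modulo $3$, and consider one class.

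Let $x$ be uniformly distributed on $\T$, and let $Y_j=F_j(x)+\eps_jZ_j$, where the $Z_j$ are independent standard complex Gaussians. Let $\Phi$ be a function of the earlier $Y_i$ in the class, with $|\Phi|\le1$. Its average over the Gaussians is
\[
\int\Phi(y)\prod_i\frac1{\pi\eps_i^2}\,e^{-|y_i-F_i(x)|^2/\eps_i^2}\,dy .
\]
As a function of $x$, this has Wiener algebra norm at most
\[
\prod_{i\le j-3}2\exp\big(3\eps_i^{-2}\|\widehat{F_i}\|_{\ell^1}^2\big)\le1/\eps_j .
\]
By \eqref{levels}, $|\E\,\Phi Y_j|\le\eps_j$. Hence the martingale differences $d_j=Y_j-\E(Y_j\mid Y_i,\ i<j)$ satisfy $\E\sum|d_j-F_j|\les\eps_1$.

Stop the martingale $\sum d_j$ when its square function $\cS_d$ first exceeds $2\dl\ld$. It is never stopped at points where $\cS\le\dl\ld$ and $\sum|d_j-F_j|\le1$. The stopped square function is at most $\min(\cS_d,2\dl\ld)+\sup|d_j|$.

The Burkholder--Davis--Gundy inequality \cite{BDG} bounds the expectation of $\Psi(|\cdot|)$ of a martingale by a constant times that of its square function, for every convex increasing $\Psi$ with $\Psi(0)=0$ and $\Psi(2s)\les\Psi(s)$. We use a Lipschitz $\Psi$ comparable to $\psi_1$. The measure of $\{x:|\sum F_j|>\ld/10,\ \cS\le\dl\ld\}$ is then
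\[
\les\eps_1+\dl^8\int_\T\psi_2\Big(\frac{\cS}{\dl\ld}\Big)dx+\sum_{j:\,\pi_j\le\dl}\int_\T\psi_1(F_j/\ld)\,dx .
\]
Integrate over $I_0$. The first term is negligible, and \eqref{S} handles the second. By the first inequality in \eqref{weakm}, the third gives $\les\ld^{-6}\int_{I_0}\sum_{\pi_j\le\dl}\pi_j^3\les\dl^2\ld^{-6}|I_0|$.
\end{proof}

Taking $\dl$ constant and using \eqref{S}, we get $|\{|u-u^0|>\ld\}|_{I_0}\les\ld^{-6}|I_0|$ for $\ld\le2^{n_0/2560}$. By \eqref{L6}, $\|u^0\|_{L^6(\T\times I_0)}\les1$. For the first bound in Proposition \ref{PROP:X}, choose $n_0\sim\log(2+\ld)$ and sum over $I_0$. For the second, choose $n_0\sim n$, cover $I$ by $O(1)$ intervals $I_0$, and sum over dyadic $1\le\ld\le2^n$.

\subsection{Proof of Proposition \ref{PROP:far}}

Assume that $\|u_i\|_X\le1$ and that $u_2$ has positive frequencies; negative ones are treated in the same way. We claim that for large $\ld$,
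\begin{equation}\label{joint}
|\{|u_1|,|u_2|>\ld\}|\les\ld^{-6}(\log\ld)^{-100}.
\end{equation}
Granting this, the decreasing rearrangement of $\min(|u_1|,|u_2|)$ is $O(s^{-1/6}\log^{-10}(2/s))$. By Proposition \ref{PROP:X}, that of $\max_i|u_i|$ is $O(s^{-1/6}\log^{1/6}(2/s))$. The proposition follows from the Hardy--Littlewood rearrangement inequality.

To prove \eqref{joint}, we may assume $\ld^2\le2N+1$. Put $R=\exp((\log\log\ld)^4)$. Then $2^L\ge R^{100}$, and $b$ exceeds any fixed power of $\log\ld$.

For dyadic $N'$ we have $\|P_{N'}u_2\|_{V^2([0,2\pi])}^2\les\log N'$. Recall that $\int\|\mathbf u(t+h)-\mathbf u(t)\|_{L^2}^2dt\les|h|\,\|u\|_{V^2}^2$. So the part of $P_{N'}u_2$ with $|\omega+\xi^2|>\Theta$ has squared $L^2$ norm $O(\Theta^{-1}\log N')$. Take $\Theta=\ld^2\sqrt{NN'}$, and let $u_2'$ be the sum of these parts. Then
\[
\|u_2'\|_{L^2(\T^2)}^2\les(L+\log N)\,2^{-L/2}\ld^{-2}N^{-1}\les R^{-1}\ld^{-4}.
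\]
Thus we may replace $\{|u_2|>\ld\}$ by $\{|v|>1\}$, where $v=2(u_2-u_2')/\ld$. By Proposition \ref{PROP:X}, $\int\psi_2(v)\les\ld^{-6}\log\ld$. Two frequencies $k>l$ of $v$ with $\xi=k-l\ge\ld^2R^{-5}$ produce time frequencies in $|v|^2$ of size
\[
|\omega|\ge\xi k-C\ld^2\sqrt{Nk}\ge\xi k/2>R^4N\xi .
\]
Hence $v$ satisfies the hypothesis of Proposition \ref{PROP:soft} at every height between $\ld R^{-1/2}$ and $\ld$.

Decompose $u=u_1$ as in the previous subsection, with $n_0\sim\log\ld$. Let $\dl$ be a sufficiently small power of $1/b$. By Lemma \ref{LEM:mart}, it remains to estimate the parts of $\{|v|>1\}$ on which $\cS>\dl\ld$ or $|u^0|>\ld/2$.

Let $\mu=c\dl\ld$. Where $\cS>\dl\ld$, the terms with $|F_j|>\pi_j^{1/2}\mu$ have $\sum|F_j|^2\ge\mu^2$. Apply Proposition \ref{PROP:soft} to each $\pi_j^{-1/2}F_j$ on each $I$. By \eqref{weights}, the first part has measure
\[
\les b^{-c}\sum_{j,I}\pi_j(I)\Big(\mu^{-6}|I|+\int\rho_I\psi_2(v)\Big)\les b^{-c}(\dl^{-6}+\log\ld)\ld^{-6}.
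\]

Finally, apply \eqref{atoms} with $p=2$ to $u^0$ on each interval of $\cI_0$. The $i$th term consists of $O(n_04^i)$ free waves of norm $O(2^{-i})$. If $|u^0|>\ld/2$, then for some $i$ this term exceeds $c2^{-i/3}\ld$. By \eqref{weakm}, and by Proposition \ref{PROP:soft} with $I=\T$, the second part has measure
\[
\les n_0\ld^{-6}\sum_{i\ge0}\min\big(4^{-i},\,4^ib^{-c}\log\ld\big)\les b^{-c/2}(\log\ld)^2\ld^{-6}.
\]
This proves \eqref{joint}, and completes the proofs of Theorems \ref{THM:1} and \ref{THM:2}.

\appendix

\section{A counting inequality on sparse sets}\label{SEC:APP}

An \emph{antichain} in a product of three ordered sets is a subset in which no two distinct elements are comparable coordinatewise. In an antichain any two coordinates determine the third. By the inequality of arithmetic and geometric means, probability vectors $p_i$ therefore satisfy
\begin{equation}\label{amgm}
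\sum_{\cA}(p_1p_2p_3)^{2/3}\le\frac13\sum_\cA(p_1p_2+p_1p_3+p_2p_3)\le1,
\end{equation}
where $p_i$ is evaluated at the $i$th coordinate. On small sets the exponent can be improved.

\begin{lemma}\label{LEM:anti}
There is $c_1>0$ such that the following holds. Let $M\ge2$, let $\cA\subset\{1,\dots,M\}^3$ be an antichain, and let $\beta=\frac23-\frac{c_1}{\log M}$. Then $\sum_\cA(p_1p_2p_3)^\beta\le1$ for all probability vectors $p_i$.
\end{lemma}

\begin{proof}
We take $c_1$ so small that $\beta\ge0.6$. H\"older's inequality gives
\begin{equation}\label{holder}
\|p^\beta\|_{\ell^{3/2}}\le e^{c_1}\|p\|_{\ell^1}^\beta .
\end{equation}
Let $t=\max_i(1-\max p_i)$, and let $t_0$ be a small absolute constant.

\smallskip\noindent
$\bullet$ \textbf{Case 1:} $t\le t_0$. Let $o$ be the triple of maximum points. Its term is at most $1-0.6t$. At most three elements of $\cA$ differ from $o$ in exactly one coordinate, and none does if $o\in\cA$. Each contributes at most $t^{0.6}$. The elements differing in exactly two coordinates form three matchings, and contribute at most $3t^{1.2}$ by Cauchy--Schwarz. The others contribute $O(t^{1.8})$ by \eqref{amgm} and \eqref{holder}. The total is at most $1$.

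\smallskip\noindent
$\bullet$ \textbf{Case 2:} $t>t_0$. Replacing $p_i$ by the normalization of $p_i^{3\beta/2}$ does not decrease $t$. In view of \eqref{holder}, it suffices to show that $\sum_\cA(p_1p_2p_3)^{2/3}\ge1-\eps$ implies $t\les\sqrt\eps$, and then to choose $c_1$ small.

We have $\frac13(x+y+z)-(xyz)^{1/3}\ge\frac13(\sqrt x-\sqrt y)^2$. So the three measures $p_ip_j$ on $\cA$ have mass $1-O(\eps)$ and differ by $O(\sqrt\eps)$ in total variation. Let $U_i(x)=\sum_{y<x}p_i(y)+\frac12p_i(x)$. For fixed $x_3$, the slice of $\cA$ is a decreasing matching between values of $x_1$ and $x_2$. On this slice,
\[
|U_1+U_2-1|\le\sum_{\rm slice}|p_1-p_2|+\Big(1-\sum_{\rm slice}p_1\Big)+\Big(1-\sum_{\rm slice}p_2\Big).
\]
The $p_3$-average of the right-hand side is $O(\sqrt\eps)$. Thus $U_1+U_2-1$ is $O(\sqrt\eps)$ in $L^1$ of each of the three measures, and the same holds for the other two pairs. It follows that $\sum_xp_i|U_i-\frac12|\les\sqrt\eps$. On the other hand,
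\[
\sum_xp_i\big(U_i-\tfrac12\big)^2=\tfrac1{12}\Big(1-\sum_xp_i^3\Big)\ge\tfrac1{12}(1-\max p_i).
\]
Hence $t\les\sqrt\eps$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LEM:count}]
Reverse the order in the third coordinate. By \eqref{mono}, $\cA$ is an antichain. So \eqref{amgm} bounds the sum by $\|f\|_{\ell^{3/2}}^3\le n^{1/2}\|f\|_{\ell^2}^3$.

Now let $A$ be sparse above $1$. We pass to a random subset with gaps, by a device from \cite{CKR}. Let $s_i=s_0R^{i/4}$ for $i\ge0$, with $\log s_0$ uniform in $[0,\frac14\log R]$. Independently, rank the points of $A$ at random. Keep $x\in A$ if, for every $i$, the highest ranked point within $101s_i$ of $x$ lies within $s_i/2$ of $x$. Let $a_x(s)$ be the number of points of $A$ within $s$ of $x$. Then $x$ is discarded with probability at most
\[
\E\sum_i\log\frac{a_x(101s_i)}{a_x(s_i/2)}\le\frac{4\log202\,\log n}{\log R}\le\frac16 .
\]
Each triple is kept with probability at least $\frac12$, so it suffices to estimate the sum over the kept points.

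Two kept points within $100s_i$ of each other select the same highest ranked point at that scale, and so they are within $s_i$. The kept points therefore split into groups of diameter at most $s_i$, at mutual distances greater than $100s_i$. By sparseness, each group at scale $s_i$ contains at most $b^4$ groups at scale $s_{i-1}$, or at most $b^4$ points if $i=0$.

By \eqref{mono}, the triples of groups at any one scale which meet $\cA$ form an antichain. Let $\beta$ be as in Lemma \ref{LEM:anti} with $M=\lfloor b^4\rfloor$. By that lemma and induction on $i$, the sum over the part of $\cA$ in a product $A_1\times A_2\times A_3$ of groups at scale $s_i$ is at most $\prod_j\|f\|_{\ell^{1/\beta}(A_j)}$. For large $i$ there is only one group. The whole sum is thus at most
\[
\|f\|_{\ell^{1/\beta}}^3\le n^{1/2-3c_1/\log M}\|f\|_{\ell^2}^3.\qedhere
\]
\end{proof}

\end{document}
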